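\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\newtheorem{Question}[equation]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sR}{\mathscr R}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\bw}{\mathbf w}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Norm}{Norm}
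\DeclareMathOperator{\Disc}{Disc}

\begin{document}

\title[Normalisers and eigenspaces]{Normalisers of parabolic subgroups of complex braid groups\\ and the Digne--Michel conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be a finite complex reflection group and let $X$ be a flat of its arrangement. We show that the normaliser quotient of the corresponding parabolic subgroup of the braid group is the fundamental group of the stratum of $X$ in the orbit space. We then lift the Lehrer--Springer theory of eigenspaces to this group. Its periodic elements, possibly twisted by an automorphism, are classified by eigenspaces meeting the open part of $X$, and these eigenspaces provide $K(\pi,1)$ spaces for their centralisers. For Coxeter groups this proves a conjecture of Digne and Michel, in all types and for all eigenvalues: the group of ribbons acting on the cohomology of a parabolic Deligne--Lusztig variety is the braid group of the relative reflection group.
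\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
Let $W\subseteq \mathrm{GL}(V)$ be a finite complex reflection group and let $M\subseteq V$ be the complement of its reflecting hyperplanes. The pure braid group $P=\pi_1(M)$ and the braid group $B=\pi_1(M/W)$ fit into an exact sequence
\[
1\to P\to B\to W\to 1 .
\]
When $W$ is a Coxeter group, $B$ is its Artin--Tits group $A$.

One obtains smaller arrangements from that of $W$ by restricting to a flat or to an eigenspace. The first operation should correspond in $B$ to taking a normaliser, and the second to taking a centraliser. In the representation theory of finite reductive groups the two operations occur together. This paper establishes the correspondence for both at once, and for every $W$.

\subsubsection{Flats and normaliser quotients}
Let $X$ be a flat, with pointwise stabiliser $W_X$, and let $X^\circ$ be the complement in $X$ of the hyperplanes not containing it. The local fundamental group at a point of $X^\circ$ is a \textit{parabolic subgroup} $B_0\subseteq B$ of type $X$, well defined up to conjugacy. Set
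\[
N(W,X)=\Norm_W(W_X)/W_X,\qquad N(B,X)=\Norm_B(B_0)/B_0,
\]
and let $N(P,X)$ be the image of $P\cap\Norm_B(B_0)$ in $N(B,X)$.

For finite Coxeter groups, Paris \cite{Par} and Godelle \cite{God03,God10} described $N(B,X)$ in terms of ribbons, and Garnier, Heng, Licata and Yacobi \cite{GHLY} identified it with $\pi_1(X^\circ/N(W,X))$. Their proof uses the chambers of the real arrangement in $X$. For complex groups, parabolic subgroups were studied by Gonz\'alez-Meneses and Marin \cite{GM} and by Garnier \cite{Gar24}, who showed among other things that their normalisers are centralisers of suitable central elements.

\subsubsection{Eigenspaces and centralisers}
Let $\phi\in\mathrm{GL}(V)$ be an element of finite order normalising $W$, and let $\zeta$ be a root of unity. Let $E$ be maximal among the $\zeta$-eigenspaces of elements of $W\phi$. Lehrer and Springer \cite{LS} proved that the group $W(E)$ induced on $E$ by its stabiliser in $W$ is again a reflection group.

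Suppose first that $E$ meets $M$. Brou\'e and Michel \cite{BM} asked whether the braid group of $W(E)$ is the centraliser of a root of the full twist $\bpi$. After partial results \cite{BDM,DM06}, the case $\phi=1$ was settled by Bessis \cite{Bes} for well-generated groups and by Garnier \cite{Gar23} for the others.

In general $E$ does not meet $M$, and Brou\'e's abelian defect group conjecture requires the general case. Let $W$ be a Coxeter group, and let $W_I$ be the pointwise stabiliser of $E$. Digne and Michel \cite{DM14} attach to $E$ a ribbon $\bw\phi$ which is a root of $\bpi/\bpi_I$, and a parabolic Deligne--Lusztig variety. The centraliser $B_\bw$ of $\bw\phi$ in the group of ribbons acts on the cohomology of this variety. The first of their conjectures about this action is that $B_\bw$ is the braid group of $W(E)$.

\subsection{Main results}

\subsubsection{Normaliser quotients via flats}
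Our first theorem extends the description in \cite{GHLY} from finite Coxeter groups to all finite complex reflection groups.

\begin{Theorem}[= Theorem \ref{thm:norm}]\label{intro:norm}
The exact sequences
\begin{gather*}
1\to\pi_1(X^\circ)\to\pi_1(X^\circ/N(W,X))\to N(W,X)\to1,\\
1\to N(P,X)\to N(B,X)\to N(W,X)\to 1
\end{gather*}
are isomorphic, and $X^\circ/N(W,X)$ is a $K(\pi,1)$ space for $N(B,X)$.
\end{Theorem}

\subsubsection{Centralisers via eigenspaces}
Let $B\phi$ be the set of lifts of elements of $W\phi$ to the universal cover of $M$. Fix $\nu\in\QQ$ and put $\zeta=e^{2\pi i\nu}$. A \textit{periodic ribbon of slope $\nu$} is a coset $\beta B_0$, where $\beta\in B\phi$ normalises $B_0$ and
\[
\beta^j\in\bpi^{j\nu}B_0\quad\text{for some $j\geq1$ with $j\nu\in\ZZ$}.
\]
For $g\in W\phi$ stabilising $X$, write $E_g=X\cap\ker(g-\zeta)$ and $E_g^\circ=E_g\cap X^\circ$, and let $N_g$ be the stabiliser of $E_g$ in $N(W,X)$. These depend only on $gW_X$.

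\begin{Theorem}[= Theorem \ref{thm:cent}]\label{intro:cent}
Projection to $W\phi$ induces a bijection from the $N(B,X)$-conjugacy classes of periodic ribbons of slope $\nu$ to the $N(W,X)$-conjugacy classes of cosets $gW_X$ with $E_g^\circ\neq\varnothing$. If $\beta B_0$ projects to $gW_X$, then $E_g^\circ/N_g$ is a $K(\pi,1)$ space for the centraliser of $\beta B_0$ in $N(B,X)$.
\end{Theorem}

Theorem \ref{intro:norm} is the case $\phi=1$, $\nu=0$, and the theorems of Bessis and Garnier on centralisers are the case $\phi=1$, $X=V$. Applying Theorem \ref{intro:cent} to a maximal eigenspace gives the following.

\begin{Corollary}[= Corollaries \ref{cor:LS} and \ref{cor:DM}]
The braid group of every Lehrer--Springer subquotient $W(E)$ is the centraliser of a periodic ribbon. In particular the conjecture of Digne and Michel holds: $B_\bw$ is isomorphic to the braid group of $W(E)$.
\end{Corollary}

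This is the group-theoretic part of the conjectures in \cite{DM14}. We do not address the other parts, which concern the image of $B_\bw$ in the endomorphisms of the cohomology.

\subsubsection{Sheets}
Both theorems follow from a statement about the universal cover $\wt M$. Its completion contains a covering space of each $X^\circ$, whose connected components we call \textit{sheets} (Section \ref{sec:sheets}). Let $\wt\cN$ be the group of all lifts to $\wt M$ of unitary maps normalising $W$.

\begin{Theorem}[= Theorem \ref{thm:general}]\label{intro:sheets}
Every finite complex reflection group has the following two properties.
\begin{enumerate}
\item[(F)] If a subgroup $\Gamma\subseteq\wt\cN$ stabilises a sheet $C$ and has a finite orbit in $C$, then the fixed set $C^\Gamma$ is non-empty and contractible.
\item[(S)] Two sheets over the same flat with the same pointwise stabiliser in $P$ are equal.
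\end{enumerate}
\end{Theorem}

For trivial $\Gamma$, property (F) contains the asphericity of $X^\circ$, proved for real groups by Deligne \cite{Del} and in all but a few complex cases by Amend, Deligne and R\"ohrle \cite{ADR}. For us this is an intermediate step. The results above need the fixed sets, and they need (S).

For well-generated $W$, we show that a sheet is equivariantly homotopy equivalent to a space of increasing step functions $F\colon\RR\to B$ satisfying
\[
F(\theta+2\pi)=m^{-1}F(\theta)\delta,\qquad F(\theta)\preceq mF(\theta),
\]
where $m\in B$ is fixed and $\delta$ is the Garside element of the dual braid monoid. Such functions are closed under pointwise meets and joins, which gives (F). An induction on ribbons gives (S). The remaining groups are treated in Section \ref{sec:general}, and Section \ref{sec:example} contains an example.

We rely throughout on Bessis's work \cite{Bes} on the Lyashko--Looijenga map. Our step functions are a relative version of his cyclic labels, and the lattice they form is modelled on Haettel's affine version of a lattice \cite{Hae}. The ribbon induction adapts arguments of \cite{Par,God03,God10}. Lemma \ref{lem:local} is a form of a result of \cite{GM}.

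We close with a question. For trivial $\Gamma$ it is a strengthening of M\"ucksch's question \cite[Problem 1.5]{Muc} on restrictions.

\begin{Question}
Do (F) and (S) hold for every aspherical central arrangement, with its group of unitary symmetries?
\end{Question}

\section{Background}

\subsection{Hyperplane arrangements and sheets}\label{sec:sheets}
Let $\cA$ be a finite set of linear hyperplanes in a Hermitian space $V$. Let $M$ be its complement, $\wt M$ the universal cover and $P$ the deck group, acting on the left. Paths are composed from left to right. A \textbf{flat} is an intersection of members of $\cA$; we include $V$ itself.

Let $X$ be a flat and $v\in X^\circ$. Choose a small open ball $D_v$ centred at $v$ and meeting only the hyperplanes that contain $X$. The inclusion of $D_v\cap M$ in the complement of these hyperplanes is a homotopy equivalence, and it factors through $M$. Hence every component of the preimage of $D_v\cap M$ in $\wt M$ is simply connected. Let $\wh M_v$ be the set of these components.

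If $v'\in X^\circ$ and $D_{v'}\subseteq D_v$, inclusion identifies $\wh M_{v'}$ with $\wh M_v$. This makes
\[
\wh X=\bigsqcup_{v\in X^\circ}\wh M_v
\]
a covering space of $X^\circ$, and $P$ is transitive on its fibres. It is the part over $X^\circ$ of the completion of $\wt M$ studied in \cite{All}.

\begin{Definition}
A \textbf{sheet} over $X$ is a connected component $C$ of $\wh X$. All points of $C$ have the same stabiliser in $P$, which we denote by $P_C$.
\end{Definition}

Any lift to $\wt M$ of a unitary symmetry of $\cA$ acts on the union of the $\wh X$. The rotations $v\mapsto e^{it}v$ lift to a flow $R_t$ which commutes with all these lifts and preserves every sheet. The \textbf{full twist} is $\bpi=R_{2\pi}\in P$.

\subsection{Complex braid groups}
From now on $\cA$ is the arrangement of a finite reflection group $W\subseteq\mathrm U(V)$. Let $\cN$ be the normaliser of $W$ in $\mathrm U(V)$ and let $\wt\cN$ be the group of lifts of its elements. We identify $B$ with the normal subgroup of $\wt\cN$ formed by the lifts of elements of $W$.

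By Steinberg's theorem the stabiliser of any $v\in X^\circ$ is the reflection group $W_X$, so $N(W,X)$ acts freely on $X^\circ$. An element of $B$ fixing one point of a sheet $C$ over $X$ projects into $W_X$, and therefore fixes all of $C$. These elements form the \textbf{parabolic subgroup} $B_C$. It is the image of $\pi_1((D_v\cap M)/W_X)$, as in \cite{GM}. It projects onto $W_X$, and $B_C\cap P=P_C$.

\subsection{The Lyashko--Looijenga map}\label{sec:LL}
From here until the end of Section \ref{sec:ribbons}, $W$ is irreducible and well-generated, of rank $n$. Put $Q=V/W$ and $Q^\circ=M/W$. The largest degree $h$ of $W$ occurs once. Choose basic invariants $f_1,\dots,f_n$ with $\deg f_n=h$; then the discriminant $\Disc$ is monic of degree $n$ in $f_n$ \cite[Theorem 2.4]{Bes}.

For $x\in Q$ and $t\in\CC$, let $x+t$ be the point obtained by adding $t$ to the last coordinate. Let $\Lambda(x)$ be the multiset of roots of $t\mapsto\Disc(x+t)$. The set
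\[
\Omega=\{x\in Q\mid \operatorname{Im}\lambda<0\text{ for all }\lambda\in\Lambda(x)\}\subseteq Q^\circ
\]
is contractible. We fix a component $\wt\Omega$ of its preimage in $\wt M$ and identify $B$ with $\pi_1(Q^\circ,\Omega)$, so that a loop $b$ lifts to a path from $\wt\Omega$ to $b\wt\Omega$. The map $t\mapsto x+t$ induces a homomorphism
\[
\rho_x\colon\pi_1(\CC\setminus\Lambda(x))\to B,
\]
where loops are based high on the imaginary axis. The image $\delta$ of a large anticlockwise circle does not depend on $x$. Let $\ell\colon B\to\ZZ$ be the winding number of $\Disc$, so that $\ell(\delta)=n$.

A \textbf{geometric basis} of $\pi_1(\CC\setminus\Lambda)$ is an ordered basis consisting of one anticlockwise meridian around each distinct point of $\Lambda$, whose product is the large circle. Any two geometric bases are related by Hurwitz moves $(a,b)\mapsto(b,b^{-1}ab)$ and their inverses \cite{Art}.

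\begin{Theorem}[Bessis]\label{thm:Bessis}
There is a submonoid $B^+\subseteq B$, the dual braid monoid, such that the following hold.
\begin{enumerate}
\item The map $\Lambda\colon Q\to\operatorname{Sym}^n(\CC)$ is proper. If $x$ is the image of a point of $X^\circ$, then $0$ has multiplicity $\operatorname{codim}X$ in $\Lambda(x)$.
\item $B$ is a Garside group with monoid $B^+$ and Garside element $\delta$. In particular the relation $a\preceq b\iff a^{-1}b\in B^+$ is a lattice order, invariant under left multiplication and under right multiplication by $\delta$. The set $S=[1,\delta]$ of simple elements is finite and generates $B^+$, and $\ell>0$ on $B^+\setminus\{1\}$.
\item If $a,b\in B^+$ and $ab\in S$, then $a$, $b$, $aba^{-1}$ and $b^{-1}ab$ lie in $S$. The square of an atom is not simple.
\item The map $x\mapsto(\Lambda(x),\rho_x)$ is a bijection from $Q$ to the set of pairs $(\Lambda,\rho)$ with the following property: $\rho$ sends a geometric basis to elements of $B^+$ whose product is $\delta$ and whose lengths are the multiplicities of the points they surround.
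\end{enumerate}
\end{Theorem}

Part (1) is \cite[Theorem 5.3 and Lemma 5.4]{Bes}; see also \cite{Dou}, which completes the proof of finiteness. Parts (2) and (3) come from the identification of $S$ with the lattice of noncrossing partitions \cite[\S8]{Bes}. Part (4) is the trivialisation theorem \cite[Theorem 7.20]{Bes}, stated there for one particular geometric basis. By (3) the condition is preserved by Hurwitz moves, so it holds for one geometric basis if and only if it holds for all. Parts (2)--(4) concern only the discriminant, so by \cite[Theorem 2.2]{Bes} it suffices to know them for groups generated by reflections of order two.

\begin{Corollary}\label{cor:conv}
A sequence $x_j$ converges to $x$ in $Q$ if and only if $\Lambda(x_j)\to\Lambda(x)$ and, for every loop $\gamma$ avoiding $\Lambda(x)$, we have $\rho_{x_j}(\gamma)=\rho_x(\gamma)$ for large $j$.
\end{Corollary}

\begin{proof}
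The conditions are clearly necessary. If they hold, the sequence is bounded by (1), and every accumulation point equals $x$ by (4).
\end{proof}

\subsection{Standard parabolic subgroups}
For $w\in S$, let $B_w^+$ and $B_w$ be the submonoid and the subgroup generated by $[1,w]$. The following facts are well known \cite{God07,GM}; we include the short proof.

\begin{Lemma}\label{lem:parab}
Let $w\in S$.
\begin{enumerate}
\item Some positive power of $w$ is central in $B_w$, and $B_w=\bigcup_{j\geq0}w^{-j}B_w^+$.
\item $B_w^+\cap[1,\delta^j]\subseteq[1,w^j]$ for all $j\geq0$.
\item $B_w^+=B_w\cap B^+$. This monoid is closed under left divisors, and $B_w$ is closed under $\wedge$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Theorem \ref{thm:Bessis}(3), the left divisors, right divisors and factors of a simple element are the same. So conjugation by $w$ permutes $[1,w]$, and (1) follows.

We claim that $ab=a\vee b$ whenever $a,b\in B^+$ and $ab\in S$. Write $ab=(a\vee b)e$, so that $e$ is a factor of $b$. An atom dividing $e$ on the left would also divide $a\vee b$ on the right, and its square would be simple. Hence $e=1$.

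It follows that $S\cap B_w^+=[1,w]$. Making a pair of divisors of $w$ left-weighted therefore gives again divisors of $w$, so all factors in the left-greedy normal form of an element of $B_w^+$ divide $w$. This gives (2). If $1\neq a\in B^+$ divides $b\in B_w^+$, then $a\wedge\delta\preceq b\wedge\delta\preceq w$. Cancelling $a\wedge\delta$ and inducting on the length, we find that $a$ and $a^{-1}b$ lie in $B_w^+$. Together with (1) this gives (3).
\end{proof}

\section{Strata and step functions}\label{sec:step}
In this section we construct a covering of each stratum of $Q$ and show that its components are equivariantly contractible.

Fix $0\leq k\leq n$, and let $\Sigma_k\subseteq Q$ be the set where $0$ has multiplicity exactly $k$ in $\Lambda(x)$. By Theorem \ref{thm:Bessis}(1), its components are the spaces $X^\circ/N(W,X)$ with $\operatorname{codim}X=k$.

\subsection{Basic construction}
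For $x\in\Sigma_k$, let $\varepsilon(x)$ be half the minimum of $1$ and the moduli of the nonzero roots. This is a continuous positive function. Define
\[
Z_k=\{(x,u)\mid x\in\Sigma_k,\ u\in\wt M\text{ lies over }x+i\varepsilon(x)\}.
\]
It is a covering space of $\Sigma_k$, and $B$ acts simply transitively on the fibres. Let $\Sigma_k^1$ and $Z_k^1$ be the subspaces where all nonzero roots have modulus $1$.

Let $z=(x,u)\in Z_k$. Call $\theta\in\RR$ \textbf{regular} if the open ray $\RR_{>0}\,ie^{-i\theta}$ contains no root. We use the following paths in $\CC\setminus\Lambda(x)$, both starting at $i\varepsilon(x)$:
\begin{itemize}
\item $c$ goes once anticlockwise around the circle $|t|=\varepsilon(x)$;
\item for regular $\theta$, the path $p_\theta$ turns clockwise along this circle through the angle $\theta$, follows the ray out to a large circle, and turns anticlockwise along the large circle through the angle $\theta$.
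\end{itemize}
Map these paths to $Q^\circ$ by $t\mapsto x+t$ and lift them from $u$. Define $m_z\in B$ and $F_z(\theta)\in B$ by requiring that the lifts end at $m_zu$ and in $F_z(\theta)\wt\Omega$ respectively. By homotopy invariance,
\begin{equation}\label{eq:locconst}
\text{$m_z$ is locally constant in $z$, and $F_z(\theta)$ is locally constant in $(z,\theta)$ where $\theta$ is regular.}
\end{equation}
We extend $F_z$ to a right-continuous step function on $\RR$.

\begin{Definition}
Let $\cL_k$ be the set of pairs $(m,F)$, where $m\in B$ has $\ell(m)=k$ and $F\colon\RR\to B$ is a right-continuous step function, nondecreasing for $\preceq$, such that for all $\theta$
\begin{equation}\label{eq:L}
F(\theta+2\pi)=m^{-1}F(\theta)\delta,\qquad F(\theta)\preceq mF(\theta).
\end{equation}
The distance between $(m,F)$ and $(m',G)$ is the measure of $\{\theta\in[0,2\pi)\mid F(\theta)\neq G(\theta)\}$ if $m=m'$, and is $2\pi$ otherwise. The group $B$ acts by $b\cdot(m,F)=(bmb^{-1},bF)$. We write $F[t]$ for the translate $\theta\mapsto F(\theta+t)$.
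\end{Definition}

Since $\ell\circ F$ increases by $n-k$ over a period, $F$ has at most $n-k$ jumps per period.

\begin{Lemma}\label{lem:Phi}
The formula $\Phi(z)=(m_z,F_z)$ defines a continuous $B$-equivariant map $Z_k\to\cL_k$, whose restriction to $Z_k^1$ is bijective.
\end{Lemma}

\begin{proof}
Write $(m,F)=\Phi(z)$. The path $p_{\theta+2\pi}$ is homotopic to $c^{-1}p_\theta$ followed by the large circle, which gives the first condition in \eqref{eq:L}. For regular $\theta<\theta'\leq\theta+2\pi$ we have
\[
F(\theta)^{-1}mF(\theta)=\rho_x(p_\theta^{-1}c\,p_\theta),\qquad
F(\theta)^{-1}F(\theta')=\rho_x(p_\theta^{-1}p_{\theta'}).
\]
The first loop surrounds only the origin, and the second is the anticlockwise boundary of a sector. Each is a product of members of a geometric basis. So its image is positive, and its length is the number of roots enclosed, counted with multiplicity. Thus $(m,F)\in\cL_k$, and $F$ jumps exactly at the non-regular angles. Equivariance is clear, and continuity follows from \eqref{eq:locconst}.

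Conversely, let $(m,F)\in\cL_k$ and let $\theta_0$ be a point of continuity of $F$. Let $\theta_1<\dots<\theta_r$ be the jumps in $(\theta_0,\theta_0+2\pi)$, and put
\[
w=F(\theta_0)^{-1}mF(\theta_0),\qquad a_j=F(\theta_{j-1})^{-1}F(\theta_j).
\]
These elements are positive, and $wa_1\cdots a_r=\delta$. A preimage $(x,u)\in Z_k^1$ must have the root $0$ with multiplicity $k$ and the root $ie^{-i\theta_j}$ with multiplicity $\ell(a_j)$. The loop around $0$ (omitted if $k=0$) and the $r$ sector loops then form a geometric basis, which $\rho_x$ must send to $w,a_1,\dots,a_r$. By Theorem \ref{thm:Bessis}(4) there is exactly one such $x$. There is then exactly one $u$ with $F_{(x,u)}(\theta_0)=F(\theta_0)$, and it satisfies $\Phi(x,u)=(m,F)$.
\end{proof}

\subsection{The radial retraction}

\begin{Lemma}\label{lem:conv}
Let $z_j=(x_j,u_j)\in Z_k$ and $z\in Z_k^1$. If $\Phi(z_j)\to\Phi(z)$ and the moduli of the nonzero roots of $x_j$ tend to $1$, then $z_j\to z$.
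\end{Lemma}

\begin{proof}
As $\Lambda$ is proper, every subsequence has a further subsequence along which $x_j$ converges to a point of $\Sigma_k^1$. Along it, choose $b_j\in B$ so that $b_jz_j$ converges to some $z'\in Z_k^1$. Then $F_{z_j}\to F_z$ and $b_jF_{z_j}\to F_{z'}$ in measure. Looking at an interval on which $F_z$ and $F_{z'}$ are constant, we see that $b_j$ is eventually equal to a constant $b$. So $z_j\to b^{-1}z'$ along the subsequence, and $b^{-1}z'=z$ by Lemma \ref{lem:Phi}.
\end{proof}

In particular $\Phi\colon Z_k^1\to\cL_k$ is a homeomorphism.

For $0\leq s<1$, let $\psi_s$ be the homeomorphism $\lambda\mapsto\lambda|\lambda|^{-s}$ of $\CC$. By Theorem \ref{thm:Bessis}(4), the pair $(\psi_s\Lambda(x),\rho_x\circ\psi_s^{-1})$ defines a point $r_s(x)\in\Sigma_k$. It depends continuously on $(s,x)$ by Corollary \ref{cor:conv}. Along any continuous path $x_s$ with $\Lambda(x_s)=\psi_s\Lambda(x)$, the homomorphism $\rho_{x_s}\circ\psi_s$ is constant. Hence
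\begin{equation}\label{eq:unique}
\text{$s\mapsto r_s(x)$ is the only continuous path from $x$ that lifts $s\mapsto\psi_s\Lambda(x)$.}
\end{equation}
Lift the homotopy $r_s$ to $Z_k$. It commutes with $B$, and $\Phi\circ r_s=\Phi$ by \eqref{eq:locconst}. Finally, let $r_1(z)$ be the point of $Z_k^1$ with the same image as $z$ under $\Phi$. Lemma \ref{lem:conv} gives joint continuity at $s=1$. We have proved the following.

\begin{Proposition}\label{prop:retract}
The maps $r_s$, $0\leq s\leq1$, form a $B$-equivariant deformation retraction of $Z_k$ onto $Z_k^1\cong\cL_k$.
\end{Proposition}

\subsection{Normaliser actions}

\begin{Lemma}\label{lem:sym}
The action of each $g\in\cN$ on $\Sigma_k$ lifts to a homeomorphism $\wt g$ of $Z_k$ which commutes with every $r_s$ and satisfies
\[
\Phi(\wt gz)=\big(\alpha(m_z),\,\alpha\circ F_z[t]\big)
\]
for some $t\in\RR$ and some automorphism $\alpha$ of the ordered group $(B,\preceq)$ fixing $\delta$.
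\end{Lemma}

\begin{proof}
The element $g$ acts on $Q$ by a graded automorphism preserving the discriminant hypersurface. Since $f_n$ is the only basic invariant of top degree, there is a character $\chi$ of $\cN$ with $g(x+t)=gx+\chi(g)t$. As $\cN$ is compact, $|\chi|=1$. Now $\Lambda(gx)=\chi(g)\Lambda(x)$, so by \eqref{eq:unique} the map $g$ and its lifts commute with $r_s$ for $s<1$, and by continuity for $s=1$. We have $\chi(e^{it/h})=e^{it}$, so it suffices to consider two cases.

Suppose $\chi(g)=1$. Then $g$ preserves $\Lambda$, $\varepsilon$ and $\Omega$, and commutes with translations. Let $\gamma$ be its lift to $\wt M$ that preserves $\wt\Omega$, and put $\alpha(b)=\gamma b\gamma^{-1}$. Then $\rho_{gx}=\alpha\circ\rho_x$. So $\alpha$ fixes $\delta$ and permutes the images of members of geometric bases. By Theorem \ref{thm:Bessis}(4) these images are exactly the nontrivial simple elements, so $\alpha(B^+)=B^+$. The map $\wt g(x,u)=(gx,\gamma u)$ satisfies the formula with $t=0$.

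Suppose $g=e^{t_0i/h}$ is a scalar. Lift the isotopy $t\mapsto e^{it/h}$ to $Z_k$ and write it as $z\mapsto z_t$. If $\theta$ is regular for $z$, then $\theta-t$ is regular for $z_t$. By \eqref{eq:locconst}, $m_{z_t}$ and $F_{z_t}(\theta-t)$ do not depend on $t$. Hence $\Phi(z_{t_0})=(m_z,F_z[t_0])$.
\end{proof}

\subsection{Meets and joins}
If $(m,F)$ and $(m,G)$ lie in $\cL_k$, then so do $(m,F\wedge G)$ and $(m,F\vee G)$, where the operations are taken pointwise. Indeed, $b\mapsto m^{-1}b\delta$ and $b\mapsto mb$ are lattice automorphisms of $B$, so both conditions in \eqref{eq:L} are preserved. Meets, joins and translations are continuous.

Write $(m,F)\sim(m',G)$ if $m=m'$ and $G[-t]\preceq F\preceq G[t]$ for some $t\geq0$. This is an equivalence relation, and each class is closed under meets, joins and translations. By \eqref{eq:L} and monotonicity,
\begin{equation}\label{eq:value}
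\text{$(m,F)\sim(m,G)$ whenever $F$ and $G$ have a value in common.}
\end{equation}

\begin{Proposition}\label{prop:lattice}
The classes of $\sim$ are the connected components of $\cL_k$. Let $\Gamma$ act on a class $\cK$ by homeomorphisms which preserve the order and commute with translations. If $\Gamma$ has a finite orbit, then $\cK^\Gamma$ is non-empty and contractible.
\end{Proposition}

\begin{proof}
If $F$ and $G$ are at distance less than $1$, then they agree somewhere in every interval of length $1$. By monotonicity,
\begin{equation}\label{eq:near}
F[-1]\preceq G\preceq F[1].
\end{equation}
So the classes are open.

The meet $F_0$ of a finite orbit lies in $\cK^\Gamma$. For $F\in\cK^\Gamma$ and $t\geq0$, put
\[
H_t(F)=\big(F\wedge F_0[t]\big)\vee F_0[-t]\in\cK^\Gamma .
\]
Then $H_0(F)=F_0$, and $H_t(F)=F$ for large $t$. By \eqref{eq:near} the bound on $t$ is locally uniform in $F$. Hence $H$ extends continuously by $H_\infty=\mathrm{id}$, and it contracts $\cK^\Gamma$. Taking $\Gamma$ trivial shows that the classes are connected.
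\end{proof}

\section{Ribbons and sheets}\label{sec:ribbons}
We now identify the components of $Z_k$ with sheets, and prove (F) and (S) for irreducible well-generated groups.

\subsection{From step functions to sheets}
Let $\wh\Sigma_k$ be the disjoint union of the $\wh X$ over the flats of codimension $k$. It is a covering space of $\Sigma_k$, and $B$ is transitive on its fibres. For $z=(x,u)\in Z_k$, lift from $u$ the half-open segment $x+it$, $\varepsilon(x)\geq t>0$. The projection of this lift to $V$ converges to a point $v$, and its tail selects an element $q(z)\in\wh M_v$. This defines a surjective $B$-equivariant map
\[
q\colon Z_k\to\wh\Sigma_k
\]
of covering spaces of $\Sigma_k$.

\begin{Lemma}\label{lem:local}
Let $\Phi(z)=(m,F)$, let $b$ be a value of $F$, and put $w=b^{-1}mb\in S$. Then the stabiliser of $q(z)$ in $B$ is $bB_wb^{-1}$.
\end{Lemma}

\begin{proof}
Write $b=F(\theta)$ with $\theta$ regular, and write $x=(y,t_0)\in\CC^{n-1}\times\CC$. Take $0<\eta\leq\varepsilon(x)$ and draw $p_\theta$ using the circle of radius $\eta$. Let $Y$ be a ball around $y$, so small that for $y'\in Y$ the multiset $\Lambda(y',t_0)$ avoids this circle and $p_\theta$. The boxes
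\[
\cO=\{(y',t_0+t)\mid y'\in Y,\ |t|\leq\eta\}
\]
form a basis of neighbourhoods of $x$. It suffices to show that for each of them the image of $\pi_1(\cO\cap Q^\circ)$, transported to $\Omega$ along $p_\theta$, is $B_w$.

Over the complement of a proper analytic subset of $Y$, the space $\cO\cap Q^\circ$ is a bundle of punctured discs. It has the section $t=i\eta$, which extends over the contractible set $Y$. Hence $\pi_1(\cO\cap Q^\circ)$ is generated by the loops in one general fibre. We may generate these by members of a geometric basis of the whole line, whose images are positive and have product $w$. These images lie in $[1,w]$, so the image is contained in $B_w$.

Conversely, the image contains $w$. Let $w=aa'$ with $a,a'\in S\setminus\{1\}$. In the pair $(\Lambda(x),\rho_x)$, replace the root $0$ by two nearby roots whose meridians, joined to the base point along $p_\theta$, map to $a$ and $a'$. By Theorem \ref{thm:Bessis}(4) this defines a point of $Q$. By Corollary \ref{cor:conv} it tends to $x$ as the two roots tend to $0$. So $a$ lies in the image.
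\end{proof}

\begin{Proposition}\label{prop:sheet}
The map $q$ sends each component $Z$ of $Z_k$ homeomorphically onto a sheet.
\end{Proposition}

\begin{proof}
The restriction of $q$ to $Z$ is a covering map onto a sheet, so we need only show that it is injective. Suppose that $z,bz\in Z$ have the same image, and put $\Phi(z)=(m,F)$. After translating by an element of $B$ we may assume $F(0)=1$. Then $m=w\in S$, and $b\in B_w$ by Lemma \ref{lem:local}.

By Proposition \ref{prop:lattice} we have $\Phi(bz)\sim\Phi(z)$. Hence for large $j$,
\[
b=bF(0)\preceq F(2\pi j)=w^{-j}\delta^j .
\]
For large $j$ the element $w^jb$ therefore lies in $B_w^+\cap[1,\delta^j]$. Lemma \ref{lem:parab}(2) gives $w^jb\preceq w^j$, that is, $b\preceq1$. Since $b$ stabilises $Z$, so does $b^{-1}$, and the same argument gives $b^{-1}\preceq 1$. Thus $b=1$.
\end{proof}

\begin{Corollary}\label{cor:F}
Irreducible well-generated groups have property (F).
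\end{Corollary}

\begin{proof}
Identify the sheet $C$ with a component $Z$ of $Z_k$, and let $\cK=\Phi(Z)$. An element of $\Gamma$ acts on $Z$ as a lift of some $g\in\cN$. Since $B$ is transitive on the fibres of $Z_k$, it agrees at one point, hence on all of $Z$, with $b\wt g$ for some $b\in B$. By Lemma \ref{lem:sym} it commutes with the $r_s$, and it acts on $\cK$ by $F\mapsto b\,(\alpha\circ F[t])$. This map preserves the order and commutes with translations. So $Z^\Gamma$ deformation retracts onto $\cK^\Gamma$, and Proposition \ref{prop:lattice} applies.
\end{proof}

\subsection{The twist of a sheet}
Fix $\kappa\geq1$ such that, for every $w\in S$, the element $w^\kappa$ is pure and central in $B_w$. Let $C$ be a sheet and let $z\in q^{-1}(C)$. By Lemma \ref{lem:local}, the element
\[
\tau_C=m_z^\kappa
\]
lies in $P_C$ and is central in $B_C$. It is locally constant in $z$, and is unchanged when $z$ is moved by $B_C$. So it depends only on $C$. Moreover,
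\begin{equation}\label{eq:tau}
\gamma\,\tau_C\,\gamma^{-1}=\tau_{\gamma C}\qquad\text{for all }\gamma\in\wt\cN .
\end{equation}
This is clear for $\gamma\in B$ and for $\gamma=R_t$. It also holds for the lifts $\gamma$ in the first case of the proof of Lemma \ref{lem:sym}, since there $q\circ\wt g=\gamma\circ q$ and $m_{\wt gz}=\gamma m_z\gamma^{-1}$. These elements generate $\wt\cN$.

Let $w\in S$ have length $k$. There is a unique $(w,F)\in\cL_k$ with $F=1$ on $[0,2\pi)$. Denote the corresponding sheet by $C_w$. Its parabolic subgroup is $B_w$ and its twist is $w^\kappa$. By \eqref{eq:value}, every sheet in $\wh\Sigma_k$ has the form $bC_w$.

Write $w^a=a^{-1}wa$. Call $a\in B^+$ a \textbf{simple ribbon} for $w$ if $wa\in S$. In that case $w^a\in S$, and
\begin{equation}\label{eq:ribbon}
a\,C_{w^a}=C_w .
\end{equation}
To see this, take the element $(w,F)\in\cL_k$ with $F=1$ on $[0,\pi)$ and $F=a$ on $[\pi,2\pi)$, and apply \eqref{eq:value} twice. Since $\delta$ is the product of $w\in B_w$ and the simple ribbon $w^{-1}\delta$, we also have
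\begin{equation}\label{eq:delta}
\delta\,C_{w^\delta}=C_w .
\end{equation}

\begin{Proposition}\label{prop:S}
Let $C$ and $C'$ be sheets over flats of the same codimension. If $\tau_C\in B_{C'}$, then $C=C'$. In particular, irreducible well-generated groups have property (S).
\end{Proposition}

\begin{proof}
We must show, for $w,w'\in S$ of equal length and $b\in B$, that
\[
w^\kappa\in bB_{w'}b^{-1}\quad\Longrightarrow\quad bC_{w'}=C_w .
\]
By \eqref{eq:delta} we may replace $(b,w')$ by $(b\delta^j,w'^{\delta^j})$, and so assume $b\in B^+$. We argue by induction on $\ell(b)$, for all $w$ and $w'$ at once. If $b=1$, then $w\preceq w'$ by Lemma \ref{lem:parab}, so $w=w'$.

Let $b\neq1$. The elements $b$ and $w^\kappa b$ are positive and lie in $bB_{w'}$. By Lemma \ref{lem:parab}(3) the same is true of their meet. If the meet differs from $b$, we replace $b$ by it and conclude by induction. So we may assume
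\[
b\preceq w^\kappa b .
\]
Let $r$ be an atom with $r\preceq b$. If $r\in B_w$, then $r$ commutes with $w^\kappa$ and fixes $C_w$, and we apply the induction hypothesis to $r^{-1}b$.

Suppose $r\notin B_w$. Define simple elements by $r_0=r$ and $wr_{j+1}=w\vee r_j$. By induction on $j$,
\[
w^jr_j=w^j\vee r .
\]
The element $a=r_\kappa$ is a simple ribbon for $w$. It is nontrivial, since $r\not\preceq w^\kappa$ by Lemma \ref{lem:parab}(3). From $r\preceq b\preceq w^\kappa b$ we get $w^\kappa a\preceq w^\kappa b$, so $a\preceq b$. The induction hypothesis applies to $w^a$, $w'$ and $a^{-1}b$, and gives $a^{-1}bC_{w'}=C_{w^a}$. Now use \eqref{eq:ribbon}.
\end{proof}

\section{Arbitrary reflection groups}\label{sec:general}
In this section we prove Theorem \ref{intro:sheets}. By the Shephard--Todd classification, an irreducible group that is not well-generated has rank two, or is $G(de,e,n)$ with $d,e\geq2$ and $n\geq3$, or is $G_{31}$.

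\subsection{Products, rank two and the monomial groups}

\begin{Lemma}\label{lem:product}
If the irreducible factors of $W$ have properties (F) and (S), then so does $W$.
\end{Lemma}

\begin{proof}
A sheet is a product $C=V^W\times\prod C_i$ of the fixed space with sheets of the factors, and $P_C=\prod P_{C_i}$. This gives (S). A group $\Gamma$ as in (F) acts linearly on $V^W$ and permutes the $C_i$. The stabiliser $\Gamma_i$ of the $i$-th factor has a finite orbit in $C_i$. The set $C^\Gamma$ is the product of a vector space and of one set $C_i^{\Gamma_i}$ for each orbit of factors.
\end{proof}

\begin{Lemma}\label{lem:rank2}
Irreducible groups of rank two have properties (F) and (S).
\end{Lemma}

\begin{proof}
There are at least three reflecting lines. So $M$ is a trivial $\CC^*$-bundle over a hyperbolic punctured sphere $Y$, and $P/\langle\bpi\rangle=\pi_1(Y)$. Over the flat $0$ there is one sheet, which is a point.

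Let $X$ be a line, with meridian $\mu\in P$. The fibre of $\wh X\to X^\circ\cong\CC^*$ is $P/\langle\mu\rangle$, and the monodromy is $\bpi$. So the sheets correspond to the cosets of a peripheral subgroup of $\pi_1(Y)$. This subgroup is its own normaliser, which gives (S). Each sheet is a copy of $\CC$ on which its stabiliser acts by translations, which gives (F).

Over $V$ the only sheet is $\wt M$, a principal $\CC$-bundle over the hyperbolic plane $\wt Y$. The group $\Gamma$ acts on $\wt Y$ by orientation-preserving isometries with a finite orbit, so $\wt Y^\Gamma$ is a point or all of $\wt Y$. An element $\gamma\in\Gamma$ acts by a translation on the fibre over $y\in\wt Y^\Gamma$. Some power $\gamma^j$, $j\geq1$, fixes a point of $\wt M$. Either this point lies over $y$, or $\gamma^j$ acts trivially on $\wt Y$, covers a scalar, and is the identity. In both cases the translation is trivial. So $\wt M^\Gamma$ is the preimage of $\wt Y^\Gamma$.
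\end{proof}

\begin{Lemma}\label{lem:monomial}
The groups $W=G(de,e,n)$ with $d\geq2$ and $n\geq3$ have properties (F) and (S).
\end{Lemma}

\begin{proof}
The arrangement of $W$ is that of the well-generated group $G(de,1,n)$. The coordinate hyperplanes form the only $W$-orbit of hyperplanes of size $n$. Hence $\cN$ permutes them. Since $G(de,1,n)$ is generated by $W$ and the unitary reflections of order $de$ in these hyperplanes, $\cN$ normalises $G(de,1,n)$. The result follows from Corollary \ref{cor:F} and Proposition \ref{prop:S}.
\end{proof}

\subsection{The group $G_{31}$}

\begin{Proposition}\label{prop:G31}
The group $G_{31}$ has properties (F) and (S).
\end{Proposition}

\begin{proof}
Let $W$ be of type $E_8$, and use primes for the objects attached to $W'=G_{31}$. Let $g_0\in W$ be a regular element for the eigenvalue $i$, put $g=-ig_0\in\cN$, and let $E$ be the fixed space of $g$. Then $W'$ is the centraliser of $g_0$ acting on $E$, and its hyperplanes are the $H\cap E$ for $H\in\cA$ \cite{Spr,LS}. The group $\cN'$ is generated by $W'$ and scalars, by the classification of reflection cosets \cite[\S3]{BMM}. So every element of $\cN'$ extends to an element of $\cN$ commuting with $g$.

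Let $\gamma$ be a lift of $g$ with a fixed point in $\wt M$; it has finite order. The set $\wt M^\gamma$ is a union of components of the preimage of $M'=M\cap E$, and it is contractible by Corollary \ref{cor:F}. We may therefore take $\wt M'=\wt M^\gamma$. Every element of $\wt\cN'$ then extends to an element of $\wt\cN$ commuting with $\gamma$, because a deck transformation with a fixed point is trivial. In the same way $P'$ is the centraliser of $\gamma$ in $P$.

Let $v\in E$. We claim that inclusion induces a bijection
\[
\wh M'_v\longrightarrow(\wh M_v)^\gamma .
\]
It suffices to show that if $O\in\wh M_v$ is stable under $\gamma$, then $O^\gamma=O\cap\wt M'$ is non-empty and connected. A radial rescaling of $D_v$ commutes with $g$, and identifies $O$ with the universal cover of the hyperplane complement of the stabiliser $W_v$. The group $W_v$ is real and is normalised by $g$. It has property (F) by Corollary \ref{cor:F} and Lemma \ref{lem:product}, and the claim follows.

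Let $X'$ be a flat of $W'$ and let $X$ be the smallest flat of $W$ containing it. Then $X'^\circ=X^\circ\cap E$, and the claim gives an equivariant identification $\wh X'=\wh X^\gamma$ of covering spaces of $X'^\circ$. By Corollary \ref{cor:F}, the sheets over $X'$ are therefore the sets $C^\gamma$, where $C$ is a $\gamma$-stable sheet over $X$.

Suppose that $\Gamma'\subseteq\wt\cN'$ stabilises $C^\gamma$ and has a finite orbit in it. Let $\Gamma$ be the group of all extensions of its elements that commute with $\gamma$. Then $\Gamma$ contains $\gamma$, stabilises $C$ and has a finite orbit. So $(C^\gamma)^{\Gamma'}=C^\Gamma$ is non-empty and contractible. This proves (F).

Suppose that two sheets $C_1^\gamma$ and $C_2^\gamma$ over $X'$ have the same pointwise stabiliser in $P'$, that is, $P'\cap P_{C_1}=P'\cap P_{C_2}$. By \eqref{eq:tau} the twist $\tau_{C_1}$ commutes with $\gamma$, so it lies in this group. Proposition \ref{prop:S} gives $C_1=C_2$. This proves (S).
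\end{proof}

Combining the results of this section with Corollary \ref{cor:F} and Proposition \ref{prop:S}, we obtain the following.

\begin{Theorem}\label{thm:general}
Every finite complex reflection group has properties (F) and (S).
\end{Theorem}

\section{Normaliser quotients, centralisers and fundamental groups}\label{sec:main}
We can now prove the main results. Let $W$ be any finite complex reflection group. Fix a flat $X$ and a sheet $C$ over it, and put $B_0=B_C$.

\subsection{Normaliser quotients}

\begin{Lemma}\label{lem:stab}
An element of $\wt\cN$ normalises $B_0$ if and only if it stabilises $C$.
\end{Lemma}

\begin{proof}
We have $\gamma B_C\gamma^{-1}=B_{\gamma C}$. The group $B_C$ determines $X$, as the fixed space of its image in $W$, and it determines $P_C=B_C\cap P$. By (S) it determines $C$.
\end{proof}

\begin{Theorem}\label{thm:norm}
The sheet $C$ is contractible and is the universal cover of $X^\circ/N(W,X)$, with deck group $N(B,X)$. The subgroup $N(P,X)$ is the deck group of $C\to X^\circ$. In particular the two exact sequences in Theorem \ref{intro:norm} are isomorphic.
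\end{Theorem}

\begin{proof}
The sheet is contractible by (F). The preimage of $\Norm_W(W_X)$ in $B$ acts on the covering $\wh X\to X^\circ/N(W,X)$, transitively on fibres. So the stabiliser of $C$ in $B$ is transitive on the fibres of $C\to X^\circ/N(W,X)$. This stabiliser is $\Norm_B(B_0)$ by Lemma \ref{lem:stab}, and each point of $C$ has stabiliser $B_0$. This proves the first statement.

An element $b\in\Norm_B(B_0)$ covers the identity of $X^\circ$ if and only if its image lies in $W_X$. Since $B_0$ projects onto $W_X$, this happens if and only if $bB_0$ meets $P$.
\end{proof}

\begin{Remark}
If $W$ is irreducible and well-generated, the stabiliser in $B$ of a component of $Z_k$ above $C$ maps isomorphically onto $N(B,X)$, by Proposition \ref{prop:sheet}. So in this case $\Norm_B(B_0)\cong B_0\rtimes N(B,X)$.
\end{Remark}

\subsection{Periodic ribbons}
Let $\phi\in\mathrm{GL}(V)$ have finite order and normalise $W$. We choose the Hermitian form so that $\phi\in\cN$. Let $\nu\in\QQ$ and $\zeta=e^{2\pi i\nu}$, and recall the notation $E_g$, $E_g^\circ$ and $N_g$ from the introduction.

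\begin{Theorem}\label{thm:cent}
\begin{enumerate}
\item Let $\beta B_0$ be a periodic ribbon of slope $\nu$, and let $g\in W\phi$ be the image of $\beta$. Then $E_g^\circ\neq\varnothing$, and $E_g^\circ/N_g$ is a $K(\pi,1)$ space for the centraliser of $\beta B_0$ in $N(B,X)$.
\item If $g\in W\phi$ stabilises $X$ and $E_g^\circ\neq\varnothing$, then there is a periodic ribbon of slope $\nu$ projecting to $gW_X$. Any two such ribbons are conjugate under $N(P,X)$.
\end{enumerate}
Consequently projection induces the bijection of Theorem \ref{intro:cent}.
\end{Theorem}

\begin{proof}
(1) By Lemma \ref{lem:stab}, the element
\[
\gamma=R_{-2\pi\nu}\,\beta
\]
stabilises $C$. It covers $\zeta^{-1}g$. For some $j\geq1$ we have $\gamma^j=\bpi^{-j\nu}\beta^j\in B_0$, so $\gamma$ has finite order on $C$. By (F), the set $C^\gamma$ is non-empty and contractible. It lies over $E_g^\circ$, which is therefore non-empty. The space $E_g^\circ$ is connected, being a complex hyperplane complement, and $\gamma$ acts on its preimage in $C$ as a deck transformation. Hence $C^\gamma\to E_g^\circ$ is a universal covering.

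Let $b\in\Norm_B(B_0)$. If $b$ centralises $\beta B_0$, then it commutes with $\gamma$ on $C$. So it stabilises $C^\gamma$, and its image lies in $N_g$. Conversely, suppose that $b$ sends one point of $C^\gamma$ into $C^\gamma$. Then
\[
\gamma^{-1}b^{-1}\gamma b=\beta^{-1}b^{-1}\beta b\in B
\]
fixes that point. It therefore lies in $B_0$, so $b$ centralises $\beta B_0$. By Theorem \ref{thm:norm}, the centraliser thus acts simply transitively on the fibres of the covering $C^\gamma\to E_g^\circ/N_g$.

(2) Choose $p\in C$ over $E_g^\circ$. Since $P$ is transitive on the fibres of $\wh X$, the map $\zeta^{-1}g$ has a lift $\gamma$ fixing $p$. Put $\beta=R_{2\pi\nu}\gamma$. It lifts $g$ and stabilises $C$. If $g^j=1$ and $j\nu\in\ZZ$, then $\bpi^{-j\nu}\beta^j=\gamma^j$ lies in $P$ and fixes $p$, so it lies in $B_0$. Thus $\beta B_0$ is a periodic ribbon of slope $\nu$.

Let $\beta'B_0$ be another one with the same projection, and put $\gamma'=R_{-2\pi\nu}\beta'$. By the proof of (1), $C^{\gamma'}$ meets the fibre of $C\to X^\circ$ through $p$. After conjugating by an element of $N(P,X)$, we may assume that $\gamma'$ fixes $p$. Then $\beta^{-1}\beta'=\gamma^{-1}\gamma'$ is an element of $B$ fixing $p$, so $\beta B_0=\beta'B_0$.

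The last statement follows because $N(B,X)\to N(W,X)$ is surjective.
\end{proof}

\subsection{The Digne--Michel conjecture}
We recall the following from \cite{Spr,LS}. The maximal members of the family of subspaces $\ker(g-\zeta)$, $g\in W\phi$, form a single $W$-orbit. If $E$ is one of them, the group $W(E)$ induced on $E$ by its stabiliser in $W$ is a reflection group. Its reflecting hyperplanes are the $H\cap E$, for $H\in\cA$ not containing $E$.

\begin{Corollary}\label{cor:LS}
Let $E$ be a maximal $\zeta$-eigenspace of $W\phi$, and let $X$ be the smallest flat containing it. Then periodic ribbons of slope $\nu$ exist and form a single $N(B,X)$-conjugacy class. The centraliser of each is isomorphic to the braid group of $W(E)$, by an isomorphism sending $\bpi B_0$ to the full twist.
\end{Corollary}

\begin{proof}
Write $E=\ker(g-\zeta)$. Then $g$ stabilises $X$, and $E_g=E$, $N_g=W(E)$. The set $E_g^\circ$ is the hyperplane complement of $W(E)$, so $\pi_1(E_g^\circ/N_g)$ is its braid group. The flow $R_t$ on $C^\gamma$ lifts the rotations of $E$, which identifies the full twists.

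Suppose that $g'\in W\phi$ stabilises $X$ and $E_{g'}^\circ\neq\varnothing$. Then $E_{g'}\subseteq wE$ for some $w\in W$. As $E_{g'}$ meets $X^\circ$, we get $X\subseteq wX$, so $w$ stabilises $X$. The elements $g'$ and $wgw^{-1}$ agree at a point of $X^\circ$, so they lie in the same coset of $W_X$. Now apply Theorem \ref{thm:cent}.
\end{proof}

Let $W$ be a finite Coxeter group, and let $\phi$ preserve the fundamental chamber. Then $\phi$ has a lift of finite order to $\wt M$, which acts on $B=A$ by the diagram automorphism. Let $I$ be a set of simple reflections and let $X$ be the fixed space of $W_I$. The standard parabolic subgroup $A_I$ is of type $X$; denote its full twist by $\bpi_I$.

Let $\sR_I\subseteq A$ be the vertex group at $I$ of the reduced ribbon groupoid. By \cite[Proposition 4.4]{God03} we have $\Norm_A(A_I)=A_I\rtimes\sR_I$. The element $\bpi/\bpi_I=\bpi_I^{-1}\bpi$ is the square of the Garside map of this groupoid. It is central in $\sR_I$, and every element of $\sR_I$ becomes positive after multiplication by a power of it.

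In the setting of \cite{DM14}, the group $W_I$ is the pointwise stabiliser of a maximal $\zeta$-eigenspace $E$ of $W\phi$, and $\bw$ is a positive ribbon from $I$ to $\phi(I)$ such that
\[
(\bw\phi)^j=(\bpi/\bpi_I)^{j\nu}\quad\text{for some $j\geq1$ with $j\nu\in\ZZ$}.
\]
The group $B_\bw$ is generated by the positive elements of $\sR_I$ commuting with $\bw\phi$. (These can equally be described by cyclic conjugation \cite[\S3]{DM14}.)

\begin{Corollary}\label{cor:DM}
The group $B_\bw$ is isomorphic to the braid group of $W(E)$.
\end{Corollary}

\begin{proof}
The element $\bpi/\bpi_I$ commutes with $\bw\phi$, so $B_\bw$ is the full centraliser of $\bw\phi$ in $\sR_I$. Conjugation by $\bw\phi$ preserves both $A_I$ and $\sR_I$. Hence the isomorphism $\sR_I\to N(A,X)$ carries $B_\bw$ onto the centraliser of $\bw\phi A_I$. This coset is a periodic ribbon of slope $\nu$, and Corollary \ref{cor:LS} applies.
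\end{proof}

\section{$D_4$-example}\label{sec:example}
We illustrate Theorem \ref{thm:cent} on the arrangement considered in \cite[\S7]{GHLY}, which is not a reflection arrangement. Let $W$ be of type $D_4$ with trivalent node $2$, let $I=\{s_2\}$, and let $X=\ker\alpha_2$. In the coordinates
\[
a=\alpha_3+\alpha_4,\qquad b=\alpha_1+\alpha_4,\qquad c=\alpha_1+\alpha_3
\]
on $X$, the seven hyperplanes are $a=0$, $b=0$, $c=0$ and $a\pm b\pm c=0$. The group $N(W,X)\cong(\ZZ/2)^3$ changes the signs of the coordinates, and the diagram automorphisms permute them.

\subsection{The untwisted case}
A sign change has an eigenvector in $X^\circ$ only if it is $\pm1$. So $\bpi/\bpi_I$ has a $d$-th root in $N(A,X)$ only for $d=1,2$, and its square root is unique up to conjugacy.

\subsection{An automorphism of order two}
Let $\phi$ exchange $a$ and $b$, and take $\nu=0$. The relevant cosets act by $(a,b,c)\mapsto(b,a,c)$ and $(a,b,c)\mapsto(-b,-a,c)$, and they are conjugate. So every element of finite order in $N(A,X)\phi$ is conjugate to $\phi$.

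The space $E_\phi^\circ$ is given by $a=b$ and $ac(4a^2-c^2)\neq0$, and $N_\phi$ changes the signs of $a$ and $c$. In the coordinates $a^2,c^2$ the quotient is the complement of three lines through the origin of $\CC^2$. Hence the subgroup of $N(A,X)$ fixed by $\phi$ is the product of $\ZZ$ and a free group of rank two.

\subsection{Triality}
Let $\phi$ have order three, and take $\nu=1/3$. A signed cyclic permutation with eigenvalue $\zeta$ is conjugate by sign changes to an unsigned one, whose $\zeta$-eigenvectors satisfy $a+b+c=0$. So $N(A,X)\phi$ contains no periodic ribbon of slope $1/3$.

\end{document}
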